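\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\title{Lifetime of the particle approximation for a self-gravitating Vlasov-Fokker-Planck equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newcommand{\dE}{\mathbb{E}}
\newcommand{\dP}{\mathbb{P}}
\newcommand{\dM}{\mathbb{M}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}
\maketitle

\begin{abstract}
We study $N$ particles in $\rr^3$ which attract each other by the exact Newton force, with no cutoff, in a confining field and a heat bath. We show that they follow any stable solution of the gravitational Vlasov-Fokker-Planck equation for a time of order $N$, and that this is optimal in quadratic Wasserstein distance. More precisely, the time at which the approximation breaks down, divided by $N$, converges to an exponential law with an explicit rate. The breakdown is caused by the collapse of a single pair of particles. The confining field need not be a gradient and the initial datum need not be close to equilibrium.
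\end{abstract}

\section*{Introduction and main results}

This paper deals with a distribution $f_t(x,v)$ of self-gravitating matter, with positions $x\in\rr^3$ and velocities $v\in\rr^3$, which solves the Vlasov-Fokker-Planck equation
\begin{equation}\label{vfp}
\partial_t f_t+v\cdot\nabla_xf_t+\big(\gamma K*\rho[f_t]-x-D(x)\big)\cdot\nabla_vf_t=\Delta_vf_t+\nabla_v\cdot(vf_t).
\end{equation}
Here $K(x)=-x/|x|^3$ is the Newton force, $\gamma>0$, and $\rho[f]$ is the space marginal of $f$. The perturbation $D$ of the confinement is bounded and Lipschitz, and we let $\delta=\|D\|_\infty+\mathrm{Lip}(D)$. The equation is meant to describe the particles $Z_i=(X_i,V_i)$, $1\leq i\leq N$, given by
\begin{equation}\label{sys}
\begin{cases}
dX_i=V_i\,dt,\\
\displaystyle dV_i=\Big(-V_i-X_i-D(X_i)+\frac\gamma N\sum_{j\neq i}K(X_i-X_j)\Big)dt+\sqrt2\,dW_i,
\end{cases}
\end{equation}
where the $W_i$ are independent Brownian motions and the $Z_i(0)$ are independent with law $f_0$. We write $\mu_t$ for their empirical measure. For how long does $\mu_t$ stay close to $f_t$?

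\medskip

For a small Lipschitz interaction, F.~Bolley, A.~Guillin and F.~Malrieu \cite{BGM} proved that the answer is ``forever'', in quadratic Wasserstein distance. They gave the Coulomb and Newton forces as the physical motivation. For those forces the equation itself is studied in \cite{Bo,BD}, and particle approximations with a cutoff in \cite{CCS,HLP}. Without cutoff, dimension two is treated on finite time intervals in \cite{BJS,DJ}. In dimension three the \emph{repulsive} force is now well understood: see \cite{FW,JW} for finite times and \cite{unif} for a time-uniform result. For the \emph{attractive} force in dimension three, the only result without cutoff that we know is by Z.~He and Z.~Lin \cite{HL2}, following their work \cite{HL1} on the repulsive case. It concerns particles without noise, on a short time interval.

The attractive case differs in nature, because the energy is not bounded below and the Gibbs measure is not normalizable. Equilibria of \eqref{vfp} can then be expected to be only metastable for the particles. Arguments based on the mean field free energy barrier predict a collapse of the cloud after a time exponential in $N$ \cite{Ch}, while stellar dynamics stresses the role of binaries \cite{He}. We show that in the distance of \cite{BGM} the lifetime is linear in $N$, and we find its law.

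\medskip

For $z=(x,v)$ we let
\[
\|f\|_w=\sup_z e^{|z|}|f(z)|,\qquad [\varphi]=\sup_{z\neq z'}\frac{|\varphi(z)-\varphi(z')|}{|z-z'|^{1/2}},\qquad
\|\nu\|_*=\sup_{[\varphi]\leq1}\langle\nu,\varphi\rangle,
\]
where $\nu$ is a signed measure of zero mass. We write $W_p$ and $d_{BL}$ for the Wasserstein and bounded Lipschitz distances. Let $P_t$ be the Markov semigroup of \eqref{vfp} when $\gamma=0$ and $D=0$, and let $F_t=\gamma K*\rho[f_t]-D$. The linearization of \eqref{vfp} along $f$ reads $\nu_t=P_t^*\nu_0+(\cL\nu)_t$, where
\[
\langle(\cL\nu)_t,\varphi\rangle=\int_0^t\Big\langle\nu_s,\;F_s\cdot\nabla_vP_{t-s}\varphi+\gamma\int K(x'-\cdot)\cdot\nabla_vP_{t-s}\varphi(z')\,f_s(z')\,dz'\Big\rangle\,ds .
\]

\noindent{\bf Assumption $(\cS)$.} The probability densities $(f_t)_{t\geq0}$ form a mild solution of \eqref{vfp}, with $\sup_t\|f_t\|_w<\infty$, which converges in $L^2$ to some $f_\infty$. This solution is linearly stable: there is a constant $C$ such that
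\[
\sup_{t\leq T}\|\nu_t\|_*\leq C\sup_{t\leq T}\|\nu_t-(\cL\nu)_t\|_*
\]
for every $T$ and every bounded measurable family $(\nu_t)_{t\leq T}$.

\medskip

This assumption holds in the weakly selfconsistent regime:

\begin{thm}\label{thm1}
There are constants $c,C>0$ such that, if $f_0$ is a probability density with $\gamma\|f_0\|_w+\delta<c$, then \eqref{vfp} has a solution starting from $f_0$ which satisfies $(\cS)$. The limit $f_\infty$ is stationary and $\|f_t-f_\infty\|_w\leq Ce^{-t/8}\|f_0\|_w$.
\end{thm}

We come to the particles. The \emph{binding energy} of the pair $\{i,j\}$ is
\[
b_{ij}=\frac{\gamma}{N|X_i-X_j|}-\frac{|V_i-V_j|^2}4 .
\]
Let $H_N$ be the first time at which some $b_{ij}$ reaches $N^2$, with $H_N=\infty$ if this does not happen before explosion. Let $S_N=\min(H_N,N\log N)$.

\begin{thm}[Propagation of chaos up to the first hard binary]\label{thm2}
Assume $(\cS)$. With probability tending to $1$ as $N\to\infty$, the solution of \eqref{sys} exists on $[0,S_N]$ and satisfies
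\[
\sup_{t\leq S_N}d_{BL}(\mu_t,f_t)\leq CN^{-1/50},\qquad
\sup_{t\leq S_N-\log N}\int_{(t-1)_+}^tW_2(\mu_s,f_s)^2\,ds\leq N^{-1/51}.
\]
\end{thm}

The time average removes the brief velocity peaks of close encounters. Given any $\vartheta>0$, we define the \emph{lifetime} $T_N$ of the approximation as the first time $t$ at which the system explodes or
\[
\int_{(t-1)_+}^tW_2(\mu_s,f_s)^2\,ds\geq\vartheta .
\]
Our main result is the following.

\begin{thm}[Law of the lifetime]\label{thm3}
Assume $(\cS)$. Then $H_N-\log N\leq T_N\leq H_N$ with probability tending to $1$, and for every $u\geq0$
\[
\lim_{N\to\infty}\dP(T_N>uN)=e^{-\lambda u},\qquad\text{where}\qquad
\lambda=\frac{16}3\,\pi^{5/2}\gamma^3\int_{\rr^6}f_\infty^2\,dx\,dv .
\]
\end{thm}

Thus propagation of chaos holds for all times $t=o(N)$. The time-uniform estimate of \cite{BGM} is false for the Newton force, however small $\gamma$ is. If the velocities under $f_\infty$ have the standard Maxwellian law, as in an isothermal sphere, the rate is $\lambda=\frac{2\pi}3\gamma^3\int\rho[f_\infty]^2dx$.

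\begin{rem}
Smallness of $\gamma$ is used only to check $(\cS)$, which we do not check in other cases. We make no claim about the system after time $H_N$; in particular convergence in $d_{BL}$ may well last longer. The exponents in Theorem~\ref{thm2} are not optimal. The noise is essential, and the mean field limit without noise on long time intervals is not addressed here.
\end{rem}

The proof splits time into short windows. In each window the particles which interact strongly form small clusters, and the other forces are removed by a Girsanov transformation acting on a few particles only. Such partial transformations appear in \cite{JTT}. Cluster decompositions of the dynamics go back to \cite{Si}, and \cite{HL1,HL2} also group particles by their accumulated interaction. To iterate up to time $N$ we must show that clusters dissolve, which we do with a stochastic form of the pseudo-conformal identity (see \cite{IR}). Only bound pairs may fail to dissolve. Their binding energy follows a one-dimensional diffusion, as in the theory of Kramers \cite{Kr} and its application to recombination by Pitaevskii \cite{Pi}, and $\lambda$ is the flux of this diffusion.

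Theorem~\ref{thm1} is proved in Section~\ref{s1}, Theorem~\ref{thm2} in Section~\ref{s2} and Theorem~\ref{thm3} in Section~\ref{s3}.

\section{Long time behaviour for the limit equation}\label{s1}

We have $P_t\varphi(z)=\dE\varphi(e^{tA}z+\xi_t)$, where $A(x,v)=(v,-x-v)$ and $\xi_t$ is centered Gaussian with covariance $\Sigma_t$. The map $e^{tA}$ has norm at most $\min(1,Ce^{-t/2})$, and at most some $\theta<1$ for $t\geq1$. The matrix $\Sigma_t$ is comparable to $\mathrm{diag}(t^3,t)$ for $t\leq1$ and to the identity for $t\geq1$. Hence
\[
|\Sigma_t^{-1/2}e^{tA}(0,u)|\leq Ck(t)|u|,\qquad k(t)=t^{-1/2}e^{-t/4}.
\]
Differentiating the Gaussian kernel gives
\begin{equation}\label{sg1}
[P_t\varphi]\leq Ce^{-t/4}[\varphi],\qquad\|\nabla_vP_t\varphi\|_\infty+[\nabla_vP_t\varphi]\leq Ck(t)[\varphi].
\end{equation}
We also have
\begin{equation}\label{sg2}
\|P_t^*u\|_w\leq C\|u\|_w,\qquad\|P_t^*\nabla_v\cdot u\|_w\leq Ck(t)\|u\|_w,\qquad
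\|P_t^*u\|_w\leq Ce^{-t/2}\|u\|_w\ \text{ if }\int u=0 .
\end{equation}
For $t\leq1$ this follows from $e^{-|z'|}\leq e^{-|z|}e^{|z-e^{tA}z'|}$. For $t\geq1$, the kernel and its gradient at $z-e^{tA}z'$ are bounded by $Ce^{-|z|+\theta|z'|}$; when $\int u=0$ one first subtracts the value of the kernel at $z'=0$.

\begin{proof}[Proof of Theorem~\ref{thm1}]
Since $\|K*\rho\|_\infty+[K*\rho]\leq C(\|\rho\|_{L^1}+\|\rho\|_\infty)$, we have $\|F_t\|_\infty+[F_t]\leq C(\gamma\|f_t\|_w+\delta)$. By \eqref{sg2}, for $c$ small the map
\[
f\mapsto P_t^*f_0-\int_0^tP_{t-s}^*\nabla_v\cdot(F_sf_s)\,ds
\]
is a contraction of the ball $\{\sup_t\|f_t\|_w\leq2C\|f_0\|_w\}$. Its fixed point solves a linear equation with bounded force $F$. By uniqueness for that equation it is the law of the associated diffusion, so it is a probability density.

Two solutions $f,\bar f$ of mass one in this ball satisfy
\[
\|f_t-\bar f_t\|_w\leq Ce^{-t/2}\|f_0-\bar f_0\|_w+Cc\int_0^tk(t-s)\|f_s-\bar f_s\|_w\,ds,
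\]
whence $\|f_t-\bar f_t\|_w\leq Ce^{-t/8}\|f_0-\bar f_0\|_w$. Taking $\bar f_t=f_{t+s}$ gives the convergence to a stationary $f_\infty$. Finally, \eqref{sg1} shows that $\sup_{t\leq T}\|(\cL\nu)_t\|_*\leq Cc\sup_{t\leq T}\|\nu_t\|_*$, which gives linear stability if $Cc\leq1/2$.
\end{proof}

\section{Particle approximation}\label{s2}

From now on $(\cS)$ holds and $N$ is large. We write $A\lesssim B$ for $A\leq C(\log N)^CB$. A quantity is \emph{negligible} if it is $O(N^{-p})$ for every $p$. The filtration is $(\cF_t)$, and $\chi$ is a smooth cutoff equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$.

\subsection*{Scales and stopping time}

We let
\[
g=\frac\gamma N,\quad\Lambda=(\log N)^2,\quad\ell=N^{-1/5},\quad r_0=N^{-3/5},\quad r_1=N^{-9/10},\quad a_0=N^{-1/10},\quad a_1=N^{-1/20}.
\]
We also let $\tau$ be a power of $1/2$ in $(N^{-\varepsilon}/2,N^{-\varepsilon}]$, and
\[
h=\tau^{2^{21}},\qquad\eta=h^{200},
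\]
where $\varepsilon>0$ is fixed so small that $\eta\geq N^{-1/10000}$. \emph{Window} $n$ is the interval $[t_n,t_{n+1}]$, with $t_n=n\tau$. It is divided into \emph{cells} of length $h$. \emph{Frame} $n$ is the union of windows $n-2$, $n-1$ and $n$.

For a pair $\{i,j\}$ we write $y=X_i-X_j$, $w=V_i-V_j$ and $b=b_{ij}$.
\begin{itemize}
\item The pair is \emph{tight} when $|y|\leq r_1$. It is \emph{bound} in a time interval if $b\geq\eta$ at some time of the interval. It is tight at such a time.
\item It is \emph{linked} in a cell $c$ if $\min_c|y|\leq r_0$ or if
\[
a_{ij}(c):=\Big(\int_cg^2|y|^{-4}\mathbf 1_{|y|\leq\ell}\,dt\Big)^{1/2}\geq a_0 .
\]
The \emph{clusters} of a union of cells are the connected components of the graph of the pairs linked in one of these cells. A set of particles is \emph{closed} if none of them is linked to a particle outside the set.
\item The \emph{size} of particle $i$ is $|X_i|+|V_i|$ if it is not in a tight pair, and $|X_i|+|V_i+V_j|+\sqrt{b_-}$ if it is tight with $j$.
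\end{itemize}
At time $t$ these notions refer to the trajectories up to time $t$ only. Let $\tilde\mu_t$ be obtained from $\mu_t$ by replacing the velocities of the tight particles by $0$. We consider the following conditions.
\begin{itemize}
\item[(C1)] $\|\tilde\mu_t-f_t\|_*<N^{-1/50}$.
\item[(C2)] Every ball of radius $\ell$ in $\rr^3$ contains fewer than $h^{-10}N\ell^3$ particles.
\item[(C3)] In the current cell $c$, $\sum_j\min(a_{ij}(c),a_0)<a_1$ for all $i$.
\item[(C4)] The clusters of the current window have at most $20$ particles, and those of the current frame at most $400$. At most $N^{9/10}$ particles are linked in the current window.
\item[(C5)] No particle has two tight partners, and all sizes are less than $\Lambda$.
\item[(C6)] At most one pair is bound in the current frame, and this pair is closed in the current window.
\end{itemize}
Let $\sigma$ be the minimum of $S_N$, the explosion time, and the infimum of the times at which a condition is violated. We speak of \emph{failure} if one of the last two times is at most $S_N$. We also declare failure, with $\sigma=0$, unless
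\[
\max_i|Z_i(0)|\leq2\log N,\qquad\min_{i\neq j}|X_i(0)-X_j(0)|\geq N^{-7/10},\qquad W_1(\mu_0,f_0)\leq N^{-1/7}.
\]
These three bounds hold with probability tending to $1$; for the last one we use $\dE W_1(\mu_0,f_0)\leq CN^{-1/6}$ \cite[Theorem 1]{FG}. The core of this section is the next statement.

\begin{prop}\label{main}
The probability of failure tends to $0$.
\end{prop}

The conditions have two immediate consequences before $\sigma$. First, the paths are \emph{tame}: each $X_i$ stays within $r_1$ of a curve with Lipschitz constant $\lesssim1$. Indeed, by (C5) we may take the curve $X_i+\frac12\sum_j\chi(|X_i-X_j|/r_1)(X_j-X_i)$.

Second, let $K^{\rm near}=\chi(|\cdot|/\ell)K$ and $G_t=\gamma(K-K^{\rm near})*\rho[\mu_t]-D$. Then
\begin{equation}\label{field}
\|G_t-F_t\|_\infty+[G_t-F_t]\leq N^{-1/600}.
\end{equation}
To see this, cut $K$ at the scale $\ell_0=N^{-1/250}$. The larger scales contribute at most $C\ell_0^{-4}N^{-1/50}$ by (C1). The dyadic scales below $\ell_0$ contribute at most $Ch^{-10}\ell_0^{1/2}$, by (C2) and the bound on $\rho[f_t]$.

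By \eqref{field} and (C3), the particles of a closed set $S$ of bounded cardinality satisfy
\begin{equation}\label{closed}
dV_i=\Big(g\sum_{j\in S\setminus i}K(X_i-X_j)-V_i+\beta_i\Big)dt+\sqrt2\,dW_i,\qquad\int_J|\beta_i|^2dt\lesssim\tau\quad\text{if }|J|\leq3\tau .
\end{equation}
Moreover the integral of $|\beta_i+X_i|$ over a unit time interval is bounded by a constant.

We call \emph{isolated dynamics} of $S$ the system \eqref{closed} with $\beta_i=0$ and with $-V_i$ replaced by $-\kappa V_i$, where $\kappa\in\{0,1\}$. It is stopped at explosion, and it commutes with space translations. The centre of mass is a Gaussian diffusion, independent of the relative motion, and its density in $\rr^6$ after a time $h$ is at most $Ch^{-6}$. When $\kappa=0$, the flow preserves Lebesgue measure for each realization of the noise. Its inverse is then, after reversal of the velocities, a flow with the same law.

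\subsection*{Pairs}

The local martingales used in pathwise estimates below form a family of polynomial cardinality, with polynomially bounded brackets. By time change, outside an event of negligible probability they all satisfy
\[
|M_t-M_s|\leq\log N\,\big(\langle M\rangle_t-\langle M\rangle_s+N^{-1}\big)^{1/2}\qquad\text{for all }s<t .
\]
Whenever an estimate is shown to hold before $\sigma$ outside such an event, we add its violation to the definitions of $\sigma$ and of failure.

A closed pair satisfies $dw=(2gK(y)-\kappa w+\beta)dt+2\,dW$, with $\kappa=1$, $\beta=\beta_i-\beta_j$ and $W$ a Brownian motion. Therefore
\begin{align}
db&=\big(\tfrac\kappa2|w|^2-3-\tfrac12w\cdot\beta\big)dt-w\cdot dW,\label{db}\\
d(y\cdot w)&=\big(\tfrac12|w|^2-2b-\kappa\,y\cdot w+y\cdot\beta\big)dt+2y\cdot dW.\label{vir}
\end{align}

\begin{lem}\label{mor}
Outside an event of negligible probability, every pair satisfies
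\begin{equation}\label{M}
\int_J\frac g{|y|}\,dt\lesssim\int_Jb_+\,dt+\eta|J|+N^{-1/20},\qquad
\int_J|w|^2dt\lesssim\int_J|b|\,dt+\eta|J|+N^{-1/20}
\end{equation}
on every interval $J\subset[0,\sigma)$ with $|J|\leq3\tau$. If the pair is closed on $J$, then
\begin{equation}\label{slow}
|b(t)-b(s)|\leq\tau^{1/3}(1+|b(s)|),\qquad s,t\in J .
\end{equation}
The same holds for the isolated dynamics, as long as no particle has two tight partners and the tight pairs satisfy $-\Lambda^2\leq b\leq N^2$.
\end{lem}

\begin{proof}
Let $r_2=g/\eta$, $\alpha(r)=(1+r^2/r_2^2)^{-1/2}$ and $\omega=(y\cdot w)\,\alpha(|y|)\chi(|y|/r_1)$. Then $|\omega|\lesssim r_2$, and the martingale part of $\omega$ has an integrand bounded by $Cr_2$. While the pair is tight, each of the boundedly many particles linked to it exerts a force at most $g/r_1^2$. So the other forces contribute $\lesssim r_2N^{4/5}$ to the variation of $\omega$, and the derivative of $\chi$ contributes $\lesssim r_2/r_1$. Since $\alpha+r\alpha'=\alpha^3$, the remaining drift is at least
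\[
\chi\cdot\big(\alpha^3|w|^2-2\alpha g/|y|\big).
\]
This is at least $g/|y|-4b_+$ if $|y|\leq r_2/10$. Otherwise it is at least $-20\eta$, and $g/|y|\leq10\eta$. This proves \eqref{M}, because $|w|^2=4g/|y|-4b$. Then \eqref{slow} follows from \eqref{db}, \eqref{M} and the bound on $\beta$ in \eqref{closed}, by a continuity argument.
\end{proof}

By \eqref{vir}, $|w|^2$ averages to $4b$ along a bound orbit. So $b$ should be close to the diffusion with generator
\[
\cA=2b\,\partial_b^2+(2\kappa b-3)\,\partial_b .
\]
For $\kappa=1$ a harmonic function of $\cA$ is
\[
q(b)=\frac1{\Gamma(5/2)}\int_0^bu^{3/2}e^{-u}du,\qquad\text{and}\qquad\cA\Phi=2b\,q'\,(\Phi'/q')'.
\]

\begin{lem}\label{avg}
Let $\Phi$ be smooth, with $\Phi=0$ for $b\leq\eta^{20}$ and $|\Phi^{(k)}|\leq\eta^{-100}/(1+b)$ for $1\leq k\leq4$. If a pair is closed on an interval $[s,t]\subset[0,\sigma)$ which meets $p$ windows, then
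\[
\Phi(b(t))-\Phi(b(s))=\int_s^t\cA\Phi(b)\,du+M_t-M_s+O(pN^{-3/10}),
\]
where $M$ is a martingale with $\langle M\rangle_t-\langle M\rangle_s\lesssim\int_s^t\Phi'(b)^2|w|^2du+pN^{-3/10}$. The same holds for an isolated pair, under the conditions of Lemma~\ref{mor}.
\end{lem}

\begin{proof}
Apply It\^o's formula to $\Phi(b)-(\kappa\Phi'+\Phi'')(b)\,y\cdot w$. By \eqref{db} and \eqref{vir} its drift is $\cA\Phi$ plus terms which all contain a factor $|y||w|$ or $|y||\beta|$. On the support of $\Phi$ we have $|y|\leq g\eta^{-20}$ and $|y||w|\leq2g\eta^{-10}$. By \eqref{M} and \eqref{slow}, the integral of $|w|^2/(1+|b|)$ over a window is $\lesssim1$.

The other particles are at distances $d_k>r_0$ from the pair, so $|\beta|\leq C|y|(1+\sum_kgd_k^{-3})$. By (C3) the integral of $\sum_kgd_k^{-3}$ over a window is at most $C(r_0^{-1}+\ell^{-3})\leq CN^{3/5}$. Hence the error is $\lesssim\eta^{-150}N^{-2/5}$ per window.
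\end{proof}

A \emph{birth} occurs when a pair which was not bound in the current frame reaches $b=\eta$. Its \emph{run} lasts until two consecutive windows have elapsed in which it is not bound, or until $\sigma$. By (C6) the pair is closed during its run.

\begin{lem}\label{runs}
\begin{itemize}
\item[(i)] Outside an event of negligible probability, each run meets at most $\eta^{-8}$ windows.
\item[(ii)] Given the past at a birth, with probability at least $1-C\eta^{1/2}$ we have $b\leq\eta^{1/2}$ during the run, and $b<\eta$ during the part of the run which starts $\tau/2$ after the birth. The same holds up to time $3\tau$ for an isolated pair started with $0\leq b\leq2\eta$.
\item[(iii)] Outside an event of negligible probability, if $b(s)\geq N^{1/2}$ then $\log b(t)=\log b(s)+2(t-s)+o(1)$ for $s\leq t<\sigma$.
\end{itemize}
\end{lem}

\begin{proof}
(i) By \eqref{M} and Lemma~\ref{avg} with $\Phi'=1$ on $[\eta/2,\eta]$, the process $b$ needs a time at least $\eta^2$ to cross $[\eta/2,\eta]$. So a run which meets $p$ windows spends a time at least $(p/3-2)\eta^2$ in $\{b\geq\eta/2\}$. Let $\Phi$ vanish for $b\leq\eta/4$ and solve $\cA\Phi=1-\chi(2b/\eta)$. The formula for $\cA$ gives $0\leq\Phi'\leq C\eta^{-3/2}/(1+b)$. Lemma~\ref{avg} then yields $p\eta^2\lesssim\eta^{-3/2}(1+\sqrt p)$, so $p\lesssim\eta^{-7}$.

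(ii) Let $\Phi$ be $b^2$, cut off for $b\leq2\eta^{20}$ and for $b\geq1/4$. Then $\cA\Phi\leq-b_++C\eta^{20}$ for $b\leq1/4$. By optional stopping, $b$ reaches $\eta^{1/2}$ with probability at most $C\eta$, and up to that time $\dE\int b_+dt\leq C\eta^2$. Hence $b$ falls below $\eta^{4/3}$ within a time $\tau/2$, unless the run ends, except with probability $C\eta^{2/3}/\tau$. From there it returns to $\eta$ with probability at most $C\eta^{2/3}$.

(iii) Take $\Phi=\log b$ for $b\geq1$. Then $\cA\Phi=2-5/b$, and the bracket is $\lesssim1/b+N^{-3/10}$ per window.
\end{proof}

\subsection*{Clusters}

\begin{lem}[Decoupling]\label{gir}
Let $s$ be the beginning of a cell, and let $S_1,\dots,S_p$ be disjoint sets of bounded total cardinality. Let $\zeta\leq\sigma\wedge(s+3\tau)$ be a stopping time such that each $S_l$ is closed on $[s,\zeta)$. After $\zeta$, continue each $S_l$ by its isolated dynamics. If $\kappa=0$ is used for $S_l$, assume that its pairs satisfy $b\leq1$ on $[s,\zeta)$.

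Given $\cF_s$, the law $P$ of these paths and the product $Q$ of the isolated laws satisfy
\[
|P(E)-Q(E)|\leq o(1)\,Q(E)+\text{negligible},
\]
uniformly in the event $E$. The same holds if \eqref{sys} is replaced by the isolated dynamics of $\bigcup S_l$, with the same $\kappa$ throughout and no restriction on $b$.
\end{lem}

\begin{proof}
The continued paths solve the isolated equations, driven by the $W_i$ plus adapted drifts. These drifts have squared $L^2$ norm $\lesssim\tau$, by \eqref{closed}, and by \eqref{M} for the friction when $\kappa=0$. For the last assertion the bound follows from the definition of links. So the logarithm of the Girsanov density is at most $\tau^{1/4}$ in absolute value, outside an event which is negligible under both measures.
\end{proof}

A pair which is not bound at some time of a frame has $b\leq1$ during the rest of the frame, by (C6) and \eqref{slow}. This will justify all our uses of $\kappa=0$. The next lemma says that clusters dissolve.

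\begin{lem}\label{disp}
\begin{itemize}
\item[(i)] Consider the isolated dynamics with $\kappa=0$ of $2$ to $20$ particles, from any initial state. Let $H\leq3\tau$ and $\eta\leq b_*\leq\varrho\leq H^3$. Suppose that on $[0,H]$ all pairs have $b\leq b_*$ and the conditions of Lemma~\ref{mor} hold. The probability that this happens and that $\sum_i|X_i-\bar X|^2\leq\varrho$ at time $H$, where $\bar X$ is the centre of mass, is
\[
\lesssim(\varrho/H^3)^{3/2}+b_*\varrho^{-2}.
\]
\item[(ii)] Outside an event of negligible probability, in each window which ends before $\sigma$, a particle which is not in a bound pair is linked in a proportion at most $C\tau^{1/2}$ of the cells.
\end{itemize}
\end{lem}

\begin{proof}
(i) Let $x,v\in\rr^d$ be the positions and velocities relative to the centre of mass, so that $d\geq3$. Let $U=\sum_{i<j}g/|x_i-x_j|$ and $u=H-t$. Set
\[
J=|x+uv|^2-2u^2U,\qquad B=\varrho+\tfrac23u^3,\qquad\Theta=B^{-d/2}e^{-J/(2B)}.
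\]
Since $x\cdot\nabla U=-U$, the process $J$ has drift $2uU+2du^2$, and its bracket has density $8u^2(J+2u^2U)$. So the drift of $\Theta$ is $\Theta U(2u^4/B^2-u/B)$.

The tight pairs are disjoint, and each of them satisfies $\frac12|y+uw|^2\geq2u^2(g/|y|-b_*)-u|y||w|$. Hence $J\geq-Cb_*$ and $\Theta\leq CB^{-d/2}$. We stop when one of the conditions fails or when $\int U\,dt$ exceeds the bound $\lesssim b_*$ given by \eqref{M}. The stopped process satisfies $\dE\Theta\lesssim H^{-3d/2}+\varrho^{-d/2-2}b_*$. On the event under study $\Theta(H)\geq\frac12\varrho^{-d/2}$, and (i) follows.

(ii) Let $h_0=h$ and $h_{j+1}=h_j^{1/2}$, so that $h_{20}=\tau^2$. We discard the first $\tau^2$ units of time of the window. Suppose that $i$ is linked in the cell which ends at time $t$. Its clusters for the intervals $[t-h_j,t]$ increase with $j$ and have between $2$ and $20$ elements, so two consecutive ones coincide. Thus some subset $S$ of its window cluster is closed on $[t-h_{j+1},t]$ and has diameter $\lesssim h_j$ at time $t$. It contains no bound pair, by (C6).

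For fixed $S$, $j$ and $t$, Lemma~\ref{gir} and (i) with $b_*=\eta$ show that this has probability at most $\tau^2$ given $\cF_{t-h_{j+1}}$. The times $t$ in one residue class modulo $h_{j+1}$ give at least $1/(2\tau)$ successive trials. By comparison with a binomial law, the proportion of successes is at most $\tau^{1/2}$, except with negligible probability. We conclude by a union bound over $S$, $j$ and the class.
\end{proof}

We next estimate volumes. Let $\dM$ be the measure on paths of the isolated dynamics with $\kappa=0$, started from Lebesgue measure. All time intervals in the next lemma lie within a frame.

\begin{lem}\label{vol}
\begin{itemize}
\item[(i)] Translate one of two given tame paths by $\xi\in\rr^3$. The set of $\xi$ for which the paths are linked has volume $\lesssim N^{-6/5}$. Moreover $\int\min(a_{ij}(c),a_0)\,d\xi\lesssim N^{-11/10}$ for each cell $c$.
\item[(ii)] Let $S$ be a union of disjoint blocks $B_0,\dots,B_p$ with given initial states, and translate $B_l$ by $\xi_l$ for $l\geq1$. For the isolated dynamics of $S$,
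\[
\int\dP(\text{links connect all the blocks while the paths are tame})\,d\xi_1\cdots d\xi_p\lesssim N^{-6p/5}.
\]
\item[(iii)] Let $|S|=k$, $B\subset S$, and let $F\geq0$ be a function of the state of $B$ at a given time $t$. Let $E$ be the following event: at time $t$, (C5) holds, $B$ contains the tight partners of its elements and all pairs outside $B$ have $b\leq\eta$; and for some $t'\geq t$ the paths are tame up to $t'$ and $S$ is connected by time $t'$. Then
\[
\dM[F\mathbf 1_E]\lesssim N^{-6(k-|B|)/5}\int F\,dz_B,
\]
where the integral is over the states allowed by (C5).
\item[(iv)] Let $k\geq2$. Consider the paths which start with all distances at least $N^{-7/10}$ and for which there is a time $t'$ such that (C5) holds before $t'$ and, by time $t'$, $S$ is connected and either some pair has reached $b=\eta$ or some particle has two tight partners. Their $\dM$-measure is $\lesssim\eta^{-5/2}N^{-3-6(k-2)/5}$.
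\end{itemize}
\end{lem}

\begin{proof}
(i) For $r_0\leq r\leq\ell$, the set of $\xi$ for which the paths come within distance $r$ has volume $\lesssim r^2$. The part of $a_{ij}^2$ due to distances larger than $r$ has integral at most $Cg^2/r$ in $\xi$. With $r=r_0$, Markov's inequality gives the first bound, and it remains true if $a_0$ is halved. By the Cauchy-Schwarz inequality on each dyadic range of distances, the second integral is $\lesssim a_0r_0^2+g\ell^{1/2}$.

(ii) We argue by induction on $p$. Just before the last merger, $S$ is the union of two closed groups of blocks; simultaneous links are ordered arbitrarily. By Lemma~\ref{gir} we may make the two groups independent. The connection of each group depends only on the translations within that group. Given these translations and the noises, the relative translation of the two groups must lie in a set of volume $\lesssim N^{-6/5}$, by (i). The negligible errors are integrated over a set of volume $\lesssim1$.

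(iii) We take as blocks $B$, the other tight pairs at time $t$ and the remaining particles. The relative states of a tight pair with $|b|\leq\Lambda^2$ satisfy
\begin{equation}\label{tightvol}
\int(1+|w|)\,dy\,dw\lesssim r_1^3\leq N^{-6/5},
\end{equation}
and all the other velocities range over sets of volume $\lesssim1$. Given the state at time $t$, the future and the reversed past are independent isolated dynamics. We halve $a_0$ to account for the cell which is cut at $t$. We sum over the partitions of the blocks into clusters of the past, and make these clusters independent in the past by Lemma~\ref{gir}. Then we apply (ii) to the future, with these clusters as blocks, and afterwards to the past of each cluster.

(iv) Stop at the first time at which one of the two events occurs, say for the particles $1,2$ or $1,2,3$. Let $\Phi$ be $1-\chi(b_{12}/\eta)$ or $\chi(|y_{12}|/2r_1)\chi(|y_{13}|/2r_1)$. It goes from $0$ to $1$. Outside an event of negligible probability, It\^o's formula then forces $1\lesssim\int(|L\Phi|+|\nabla_v\Phi|^2)\,dt$, where $L$ is the generator. We integrate this with (iii), adding tight partners to $B$ by \eqref{tightvol}. In the second case the integral over the three particles is $\lesssim r_1^5=N^{-9/2}$, which is small enough. In the first case the integrand is at most
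\[
C\Big(\eta^{-1}+\eta^{-2}|w|^2+\eta^{-1}|y||w|\sum_{l>2}g|y_{1l}|^{-3}\Big)\mathbf 1_{\eta/2\leq b\leq\eta}.
\]
A direct computation gives, for $s>0$,
\begin{equation}\label{omega}
\int\mathbf 1_{b\geq s}\,dy\,dw=\frac{8\pi^3}3g^3s^{-3/2},\qquad\int|w|^2\mathbf 1_{b\geq s}\,dy\,dw\leq Cg^3s^{-1/2}.
\end{equation}
So the first two terms give $Cg^3\eta^{-5/2}$. For the third one we put $l$ in $B$. Since $|y_{1l}|\geq r_1$, the integral over the three particles is $\lesssim g^5\eta^{-3}$, which is again small enough.
\end{proof}

\noindent{\bf Quiet cells.} We now explain how Lemma~\ref{vol} applies to \eqref{sys}. Consider an event which involves a bounded number of clusters of frame $n$, of bounded cardinality, at a time $t\leq\sigma$ of window $n$. We select a cell $[s,s+h]$ of window $n-2$ in one of two ways.
\begin{itemize}
\item[(A)] Call \emph{blocks} the clusters of $[t_{n-2},s]$. They are $\cF_s$-measurable and have at most $20$ particles. Our clusters result from a bounded number of mergers, so there is a cell in which each of their blocks is closed. We use $\kappa=1$.
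\item[(B)] If our clusters contain no pair bound in window $n-2$, then by Lemma~\ref{disp}(ii) there is a cell in which all their particles are unlinked. We take the single particles as blocks, replace the clusters by the \emph{late clusters} formed by the links after $s$, and use $\kappa=0$.
\end{itemize}
In both cases we sum over $s$, which costs a factor $h^{-1}$, condition on $\cF_s$, and sum over the blocks involved. We apply Lemma~\ref{gir} to the blocks during the cell, and then to the clusters. Up to a constant factor and a negligible error, the clusters become independent isolated systems, in which the centre of mass of each block starts with a density at most $Ch^{-6}$ and ranges over a set of volume $\lesssim1$. By Lemma~\ref{vol}, each block which has to be connected to the others costs a factor
\begin{equation}\label{cost}
\lesssim N\cdot h^{-6}\cdot N^{-6/5}\leq N^{-0.19},
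\end{equation}
where $N$ accounts for its choice. The same construction works with window $n-1$ in place of window $n-2$. For $n\leq1$ the bounded initial density replaces the quiet cell.

\begin{proof}[Proof of Proposition~\ref{main}]
There are $\lesssim N/\tau$ windows before $S_N$. We go through the possible causes of failure.

\medskip

{\it Step 1. Frame clusters.} The first cluster of a frame with more than $400$ particles has at most $800$ of them, simultaneous links being ordered arbitrarily. It contains at least $21$ blocks of type (A). By \eqref{cost} this has probability $\lesssim h^{-1}N^{1-20\times0.19}\leq N^{-2}$ per window. From now on we may assume that the frame clusters have at most $400$ particles up to and including time $\sigma$.

\medskip

{\it Step 2. Bound pairs.} By (B) and Lemma~\ref{vol}(iv), the expected number of births in a given window before $\sigma$ is $\lesssim h^{-13}\eta^{-5/2}/N$. With Lemma~\ref{runs}(i) we get
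\begin{equation}\label{births}
\dE\,\#\{\text{births}\}\lesssim h^{-14}\eta^{-5/2},\qquad\dE\,\#\{\text{windows which meet a run}\}\lesssim\eta^{-11}.
\end{equation}
Suppose that (C6), or the first part of (C5), fails in window $n$. There are three cases.

First, a pair bound in window $n-2$ may be linked to a third particle. This pair is known at time $t_{n-1}$. We use (A) in window $n-1$, with the pair as one block, and get a conditional probability $\lesssim h^{-1}N^{-0.19}$. By \eqref{births} the total probability of this case tends to $0$. We exclude it in what follows, so that a pair bound in window $n-2$ is a cluster of frame $n$.

Second, another pair bound in the frame may be linked to a third particle, or a particle may have two tight partners. By (B) there is then a late cluster with at least three particles to which Lemma~\ref{vol}(iv) applies. This has probability at most $N^{-1.18}$ per window.

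Third, a pair may be born while another one is bound in the frame. If the latter was bound in window $n-2$, we condition on $\cF_{t_{n-1}}$ and use (B) in window $n-1$. The total probability is then $\lesssim\eta^{-11}N^{-0.99}$. Otherwise (B) gives either one late cluster as in the second case, or two late clusters which each contain a birth. The latter event has probability at most $N^{-1.98}$ per window.

We may now assume that (C6) holds up to and including time $\sigma$.

\medskip

{\it Step 3. Conditions {\rm(C2)}, {\rm(C3)} and {\rm(C4)}.} A window cluster with more than $20$ particles lies in a late cluster, so it has probability at most $N^{-2}$ per window by (B). For the other conditions we use moments of a large fixed order $p$.

Suppose that more than $N^{9/10}$ particles are linked in window $n$. Then there are at least $cN^{9p/10}$ $p$-tuples of such particles which lie in distinct frame clusters, none of which is a pair bound in window $n-2$. By (B) the expected number of these tuples is $\lesssim h^{-1}N^{0.81p}$.

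Suppose that (C3) fails for $i$ and $c$. Each cluster contributes at most $400a_0\ll a_1$ to the sum. So the sum of $\prod_{l\leq p}\min(a_{ij_l}(c),a_0)$, over the $j_l$ lying in distinct frame clusters which do not contain $i$, is at least $(a_1/2)^p$. By (A) and Lemma~\ref{vol}(i), its expectation is $\lesssim h^{-1}(h^{-6}N^{-1/10})^p$.

Suppose that (C2) fails. Since the paths are tame, the same particles lie in a ball of radius $3\ell$, with centre and earlier time taken in a grid of mesh $N^{-1}$. By (A), the expected number of $p$-tuples from distinct clusters in such a ball is $\lesssim h^{-1}(Nh^{-6}\ell^3)^p$. This is to be compared with $c(Nh^{-10}\ell^3)^p$.

In the three cases Markov's inequality gives a negligible probability, since $p$ is arbitrary.

\medskip

{\it Step 4. Sizes.} We first record two pathwise facts, valid before $\sigma$.

(a) During a window, the largest size in a cluster stays below $C(1+\text{its initial value})$. Indeed, if the cluster contains no bound pair, its energy $\sum\frac12|V_i|^2-\sum_{i<j}g/|X_i-X_j|$ varies by at most $1$, by \eqref{closed} and \eqref{M}. By (C5), up to an additive constant this energy is comparable to the sum of the squared velocity parts of the sizes. If the cluster is a bound pair, then $b\geq-1$ and $|y|\leq1$ by \eqref{slow} and tameness. So both sizes are comparable to $1+|\bar Z|$, where $\bar Z$ is the centre of mass, and $\bar Z$ varies by at most $1$. This comparison holds during the whole run.

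(b) While $i$ is unlinked, $|Z_i(t)|\leq Ce^{-(t-s)/2}|Z_i(s)|+C\log N$. This follows from Duhamel's formula for the linear drift $A$ and from the remark after \eqref{closed}. The same holds for $\bar Z$ during a run.

Call window $n$ \emph{active} for $i$ if $i$ is linked in it and does not belong to a pair bound in window $n-2$ or $n-1$. After its last active window, a particle is in a run for some time and is then unlinked. Let $C_1$ be a large constant and $l\geq1$. Suppose that the size of $i$ reaches $C_1^{l+1}\log N$ at some time before $\sigma$. By (a) and (b), there is then a window $n\geq2$, active for $i$ and at most $\log N$ earlier, such that some particle $j$ of the cluster of $i$ in frame $n$ had size at least $C_1^l\log N$ at time $t_{n-2}$.

For given $j$ and $n$, case (B) applies to this cluster. One of the at most $20$ particles connected to $j$ during $[t_{n-2},s]$ must have a link after $s$. So the event has probability at most $N^{-0.18}$ given $\cF_{t_{n-2}}$. Let $m_l$ be the expected number of couples $(j,n)$ such that $t_n<\sigma$ and $j$ has size at least $C_1^l\log N$ at time $t_n$. We have shown that $m_{l+1}\lesssim\tau^{-1}N^{-0.18}m_l$. Since $m_1\leq N^{2.1}$, with probability tending to $1$ all sizes stay below $C_1^{21}\log N\ll\Lambda$. A size jumps at most by a bounded factor, so (C5) does not fail.

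\medskip

{\it Step 5. Condition {\rm(C1)}.} Let $\nu_t=\tilde\mu_t-f_t$. By discretization and mollification at scale $N^{-1/20}$, there is a family of at most $\exp(N^{1/3})$ smooth functions $\phi$, with $[\phi]\leq C$ and $|\nabla\phi|\leq CN^{1/40}$, which has the following property. Every $\varphi$ with $[\varphi]\leq1$ and $\varphi(0)=0$ is within $CN^{-1/40}$ of some $\phi$ on the ball of radius $\Lambda^2$. The measures $\tilde\mu_s$ and $f_s$ give negligible weight to $\{|z|>\Lambda^{3/2}\}$. So replacing $\varphi$ by $\phi$ changes $\langle\nu_t,\varphi\rangle$ and $\langle(\cL\nu)_t,\varphi\rangle$ by $\lesssim N^{-1/40}$.

Fix $\phi$ and $t$. In each window we apply It\^o's formula to $P_{t-s}\phi(Z_i(s))$ until particle $i$ becomes linked; before that it is not tight. For the rest of the window we bound the increment directly, using (C5). For $t<\sigma$ this gives
\[
\langle\nu_t,\phi\rangle=\langle\nu_0,P_t\phi\rangle+\int_0^t\big\langle G_s\tilde\mu_s-F_sf_s,\nabla_vP_{t-s}\phi\big\rangle\,ds+R .
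\]
We have $|\nabla P_u\phi|\leq Ce^{-u/2}N^{1/40}$, and $R$ has three parts.
\begin{itemize}
\item The linked particles contribute $\lesssim\tau^{-1}N^{-1/10+1/40}$, by (C4).
\item The force $K^{\rm near}$ on the unlinked particles contributes at most $Ca_1h^{-1/2}N^{1/40}$, by (C3).
\item The martingale has bracket at most $CN^{-1+1/20}$. Outside an event of negligible probability it is at most $N^{-1/5}$, for all $\phi$ and all $t$ in a grid of mesh $N^{-1}$.
\end{itemize}
Between grid times, $\nu_t$ and $(\cL\nu)_t$ vary by $\lesssim N^{-1/10}$ in the norm $\|\cdot\|_*$. The initial term is at most $CN^{-1/14}$. Next we write
\[
G\tilde\mu-Ff=F\nu+\gamma(K*\rho[\nu])f-\gamma(K^{\rm near}*\rho[\mu])f+(G-F)\nu .
\]
The first two terms give $\cL\nu$. The third one gives at most $C\ell$, since $\rho[f]$ is bounded. The last one gives $o(1)\sup_s\|\nu_s\|_*$, by \eqref{field} and \eqref{sg1}. Hence
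\[
\sup_{t<\sigma}\|\nu_t-(\cL\nu)_t\|_*\leq N^{-1/45}+o(1)\sup_{t<\sigma}\|\nu_t\|_* .
\]
By $(\cS)$ we get $\sup_{t<\sigma}\|\nu_t\|_*\leq CN^{-1/45}$. The jumps of $\nu$ are $\lesssim N^{-1/10}$, so (C1) does not fail.

\medskip

{\it Step 6. Explosion.} Here $N$ is fixed. Before $\sigma$ all coordinates are bounded, except the relative velocities of disjoint tight pairs, which satisfy $|b|\leq N^2$. So an explosion at time $\sigma$ forces $\liminf|y|=0$ for one of these pairs. The law of the system at time $t$ has density at most $e^{3Nt}\|f_0\|_\infty^N$. For small $r$, the probability that $|y|$ reaches $r$ before $\sigma$ is therefore at most
\[
\frac1r\,\dE\int_0^\sigma|w|\mathbf 1_{|y|\leq2r}\,dt\leq\frac{C_N}r\int|w|\mathbf 1_{|y|\leq2r,\,|b|\leq N^2}\,dy\,dw\leq C_Nr .
\]
We conclude by letting $r\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
In the absence of failure we have $\sigma=S_N$. The measures $\mu_t$ and $\tilde\mu_t$ differ by at most $N^{9/10}$ particles, so (C1) gives the bound on $d_{BL}$.

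The measure $\tilde\mu_t$ is supported in a ball of radius $C\Lambda$ and $f_t$ has exponential tails. By Kantorovich duality for the distance $|z-z'|^{1/2}$, (C1) thus gives $W_2(\tilde\mu_t,f_t)^2\lesssim N^{-1/50}$. By Lemma~\ref{runs}(iii), all pairs have $b\leq N^{1/2}$ before time $S_N-\log N$, and at most one is bound at a time. By (C4), (C5) and \eqref{M}, the integral of $N^{-1}\sum_{i\text{ tight}}|V_i|^2$ over a unit time interval is then $\lesssim N^{-1/10}$. This bounds the integral of $W_2(\mu_t,\tilde\mu_t)^2$ and concludes the proof.
\end{proof}

\section{Binary formation and the law of the lifetime}\label{s3}

To prove Theorem~\ref{thm3} we count each bound pair with its probability $q(b)$ of collapsing, and compute the rate at which this count grows. We let
\[
\Phi(b)=\int_0^bq'(u)\big(1-\chi(u/2\eta)\big)\,du,\qquad\psi=\cA\Phi=-\frac b\eta\,q'(b)\,\chi'(b/2\eta),
\]
with $\chi$ nonincreasing and $\Phi=0$ for $b\leq\eta$. Then $0\leq\psi\leq1$, the function $\psi$ is supported in $[\eta,2\eta]$, and $|\Phi-q|\leq C\eta^{5/2}$ on $[0,\infty)$. By \eqref{omega} the density of states is $4\pi^3g^3b^{-5/2}$, so
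\begin{equation}\label{mpsi}
m:=\int\psi(b)\,dy\,dw=(1+o(1))\frac{8\pi^3g^3}{\Gamma(5/2)}=(1+o(1))\frac{32}3\pi^{5/2}g^3 .
\end{equation}
In particular $\frac12N^2m\|f_\infty\|_{L^2}^2=(1+o(1))\lambda/N$.

At a time of window $n$, we call a pair \emph{old} if it was bound in window $n-2$, and \emph{fresh} otherwise.

\begin{prop}\label{rate}
Uniformly in $t\in[\sqrt N,N\log N]$, if $t$ lies in window $n$ then
\[
\dE\Big[\mathbf 1_{t<\sigma}\sum_{\text{fresh pairs}}\psi(b_{ij}(t))\Big]=\frac\lambda N\big(\dP(\sigma>t_{n-1})+o(1)\big)+O\big(\dP(t_{n-1}<\sigma\leq t)\big).
\]
\end{prop}

\begin{proof}
Let $s=t_{n-1}$, $H=t-s\in[\tau,2\tau]$ and $R=h^{10}$. Let $u(z,z')$ be the expectation of $\psi(b(H))$ for an isolated pair with $\kappa=0$ started at $(z,z')$. Call a pair \emph{separated} if $|y(s)|\geq R$. Call it \emph{admissible} if moreover both its particles are unlinked in window $n-2$. Admissible pairs are fresh. On $\{\sigma>s\}$ we let
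\[
\Xi=\sum_{\text{admissible pairs}}u(Z_i(s),Z_j(s)).
\]

{\it Step 1. Two estimates for an isolated pair.} Start from $|y|\geq R$, with velocities $\lesssim1$. During a time $R^2$ the distance stays above $R/2$, except with negligible probability, and the force can be removed as in Lemma~\ref{gir}. The relative state then has density at most $CR^{-12}$. By invariance of Lebesgue measure,
\begin{equation}\label{ubound}
u\leq CR^{-12}m+\text{negligible}.
\end{equation}
This remains true given the noise of one of the two particles, provided that its oscillation during the time $R^2$ is at most $1$.

Start instead from $b\in[\eta,2\eta]$. By Lemma~\ref{runs}(ii) and Lemma~\ref{disp}(i) with $b_*=\eta^{1/2}$, at each time of $[\tau/2,2\tau]$ we have
\begin{equation}\label{evap}
\dP(|y|\leq3R)\lesssim h^{25}.
\end{equation}
By \eqref{M} and \eqref{slow}, it follows that $(y,w)$ at such a time tends to $0$ in probability as $N\to\infty$.

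\medskip

{\it Step 2. We show that $\Xi=(1+o(1))\lambda/N$ on $\{\sigma>s\}$.} Let $p$ be the transition density of $dX=V\,dt$, $dV=\sqrt2\,dW$ over the time $R^2$. Let $\tilde f=N^{-1}\sum_ip(Z_i(s),\cdot)$, where the sum is over the particles unlinked in window $n-2$. By (C1) and (C4), $\tilde f$ differs by $o(1)$ in $L^2$ from $\int p(z,\cdot)f_s(z)\,dz$. Hence $\tilde f\to f_\infty$ in $L^2$, uniformly.

As in Step 1, we may let the admissible pairs move freely during the time $R^2$. The sum of their laws at time $s+R^2$, once symmetrized, then lies between
\[
\tfrac12N^2\,\tilde f\otimes\tilde f\,\mathbf 1_{|y|\geq3R}\qquad\text{and}\qquad\tfrac12N^2\,\tilde f\otimes\tilde f,
\]
up to a factor $1+o(1)$ and a negligible mass. For the remaining time $H-R^2$ we reverse the relative motion and integrate over the centre of mass. The upper bound on $\Xi$ becomes
\[
\frac{N^2}2\int\psi(b)\;\dE\Big[\int\tilde f(z+\tfrac12\Delta)\tilde f(z-\tfrac12\Delta)\,dz\Big]\,dy\,dw,
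\]
where $\Delta$ is the relative state reached by the reversed motion from $(y,w)$. The lower bound has an additional indicator that the distance in $\Delta$ is at least $3R$. By Step 1, $\Delta\to0$ and this indicator tends to $1$ in probability. The inner integral is bounded and tends to $\|f_\infty\|_{L^2}^2$. The claim follows from \eqref{mpsi}.

\medskip

{\it Step 3. Upper bound.} We apply (B) to a fresh pair with $\psi(b(t))>0$. If its late cluster contains a third particle, Lemma~\ref{vol}(iii) bounds the total contribution by $\lesssim h^{-13}N^2m\,N^{-0.19}$. If its late cluster is the pair itself and the pair is not separated, time reversal and \eqref{evap} bound the total contribution by $\lesssim h^{-13}N^2m\,h^{25}$. Both are $o(1/N)$.

The remaining pairs are separated and closed on $[s,t]$. By Lemma~\ref{gir} each of them contributes at most $(1+o(1))u$ given $\cF_s$, up to a negligible error. At most $N^{19/10}$ of them are not admissible, by (C4), and these contribute $o(1/N)$ by \eqref{ubound}. Step 2 gives the upper bound.

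\medskip

{\it Step 4. Lower bound.} For an admissible pair, let $\zeta_{ij}$ be the minimum of $\sigma$ and the first time after $s$ at which it is linked to a third particle. Continue the pair after $\zeta_{ij}$ by its isolated dynamics, with the same Brownian motions. Let $\psi_{ij}$ be the resulting value of $\psi(b(t))$. By Lemma~\ref{gir} and Step 2,
\[
\dE\Big[\mathbf 1_{\sigma>s}\sum\psi_{ij}\Big]=\frac\lambda N\big(\dP(\sigma>s)+o(1)\big).
\]
It remains to remove the pairs with $\zeta_{ij}\leq t$.

Suppose first that the pair is linked to a third particle before $\sigma$. We apply (A) to the cluster of this third particle just before the link. The particles $i$ and $j$ are unlinked in the quiet cell, and we use $\kappa=0$ for the pair. By invariance of Lebesgue measure for the pair, and by Lemma~\ref{vol}(i)--(ii) for the other cluster, the total contribution is $\lesssim h^{-13}N^2m\,N^{-0.19}=o(1/N)$.

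There remains the event $\{s<\sigma\leq t\}$. Since $0\leq\psi\leq1$, we have
\[
\sum\psi_{ij}\leq1+\sum_{\{i,j\}\neq\{k,l\}}\psi_{ij}\psi_{kl}.
\]
The constant $1$ gives the error term of the statement. For two distinct pairs, the continued relative motions solve the isolated two-body equation with small adapted drifts, as in Lemma~\ref{gir}. Their noises $W_i-W_j$ and $W_k-W_l$ are jointly nondegenerate, so both drifts can be removed at once. One particle of the second pair, say $l$, is not in the first pair. We apply \eqref{ubound} to the second pair given all the noises but $W_l$, and then to the first pair. The double sum thus has expectation at most $CN^4R^{-24}m^2=o(1/N)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
Fix $u>0$, and let $T=uN$ and $Y_t=\sum_{i<j}\Phi(b_{ij}(t))$. Before $\sigma$ at most one term of $Y_t$ is nonzero, and the corresponding pair is closed. By Lemma~\ref{avg} and \eqref{births},
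\begin{equation}\label{ito}
\dE\big[Y_{T\wedge\sigma}\mathbf 1_{\sigma>0}\big]=\dE\int_0^{T\wedge\sigma}\sum_{i<j}\psi(b_{ij}(t))\,dt+o(1),
\end{equation}
where $Y_\sigma$ is understood as a left limit.

Consider the left-hand side. If $\sigma\leq T$ and there is no failure, then $\sigma=H_N$ and $Y_\sigma=1+o(1)$. If $\sigma>T$, then $Y_T=0$ unless a run is in progress at time $T$. This has probability $\lesssim\eta^{-11}/N$, by the bound on births per window and Lemma~\ref{runs}(i). By Proposition~\ref{main}, the left-hand side of \eqref{ito} is therefore $\dP(\sigma\leq T)+o(1)$.

On the right-hand side, the same bound shows that the times $t\leq\sqrt N$ contribute $o(1)$. Old pairs also contribute $o(1)$. Indeed, an old pair contributes only if its binding energy is at least $\eta$ at some time of its run later than $\tau$ after its birth. By Lemma~\ref{runs}(ii) this has probability at most $C\eta^{1/2}$ per birth. From the first such time on, we apply Lemma~\ref{avg} to $\Phi-\tilde q$, where $\tilde q$ is $q$ cut off for $b\leq2\eta^{20}$. We have $|\Phi-\tilde q|\leq C\eta^{5/2}$ and $\cA(\Phi-\tilde q)=\psi+O(\eta^{30})$. So the expected integral of $\psi$ over the rest of the run is at most $C\eta^{5/2}$. By \eqref{births} the total contribution of old pairs is $\lesssim h^{-14}\eta^{1/2}$, which tends to $0$.

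For the fresh pairs we integrate Proposition~\ref{rate} in time. The integral of $\dP(t_{n-1}<\sigma\leq t)$ is at most $2\tau$. So \eqref{ito} becomes
\[
1-\dP(\sigma>uN)=\lambda\int_0^u\dP(\sigma>u'N)\,du'+o(1),
\]
locally uniformly in $u$. By Gronwall's lemma, $\dP(\sigma>uN)\to e^{-\lambda u}$. In particular $\sigma=H_N$ with probability tending to $1$.

It remains to compare $H_N$ and $T_N$. Theorem~\ref{thm2} gives $T_N\geq H_N-\log N$. On the other hand, by Lemma~\ref{runs}(iii) one closed pair has $b\geq cN^2$ on $[H_N-1,H_N]$. Integrating \eqref{vir} over this interval gives $\int|w|^2dt\geq cN^2$. The second moment of $f_t$ is bounded, so
\[
\int_{H_N-1}^{H_N}W_2(\mu_t,f_t)^2\,dt\geq cN-C .
\]
Hence $T_N\leq H_N$, and the proof is complete.
\end{proof}

\end{document}
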